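\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Hop}{\mathrm{Hop}}
\newcommand{\Match}{\mathrm{Match3}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Small Softmax Encoders Follow Exactly $(3^L+1)/2$ Pointers\\ in $L$ Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consecutive depths of transformers have been separated when attention is causally masked or position information is limited. For encoders with arbitrary position embeddings and growing width, the known lower bounds of this kind are conditional or stop at one layer. We determine exactly how much each layer contributes to pointer chasing, in which each of $N$ positions holds a pointer and must report the position $k$ hops away. A softmax encoder with $L$ layers and logarithmic width and weights solves this task when $k\le(3^L+1)/2$. For any larger constant $k$, it needs width or weights $N^{\Omega(1/L^3)}$ to give the right answer constant probability, even with exact real arithmetic. The proof goes through hard attention, which we show simulates, layer for layer, any softmax encoder that tolerates small errors in attention. We then use the same method to obtain tight depth bounds for growing $k$, and to prove the constant-depth case of the Match3 conjecture of Sanford, Hsu and Telgarsky for these encoders.
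\end{abstract}

\section{Introduction}

A basic question about the expressivity of transformers \citep{vaswani} is what additional layers buy. \citet{yca} proved that every layer adds power to masked hard-attention transformers without position embeddings, and they named softmax attention and unrestricted position embeddings as limitations of their theory. Depth hierarchies for softmax attention have since been proved under causal masking \citep{cpw,knee}. In this paper, we prove one for \emph{encoders}, in which every position may attend to every other. It is unconditional, it allows arbitrary position embeddings and polynomial width, and it locates the threshold exactly.

\begin{table}[h]\centering\small
\begin{tabular}{lll}
\toprule
Encoder with $L$ layers & Enough if $k\le(3^L+1)/2$ & Needed if $k>(3^L+1)/2$\\
\midrule
hard attention (\S\ref{sec:hard}) & $3$ heads & $H\ge N^{\Omega(1/L)}$\\
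softmax, tolerating error $\eta$ (\S\ref{sec:equiv}) & $3$ heads, $\eta=\frac14$, $d=\lceil\log N\rceil$ & $H\eta^{-2}\log(Nd)\ge N^{\Omega(1/L)}$\\
standard softmax, exact (\S\ref{sec:standard}) & size $O(\log N)$ & size $N^{\Omega(1/L^3)}$\\
\bottomrule
\end{tabular}
\caption{Following $k$ pointers among $N$ positions, for constant $k$ and $L$. Here $H$ counts heads, $d$ is the dimension of the value vectors, and size bounds both width and weights.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} summarizes the main results. One layer can join a stretch of a pointer chain to the stretch before it and the stretch after it, tripling its length. We prove that a small encoder cannot do better, whatever its heads attend to.

We use hard attention as an intermediate model. A softmax head can be approximated by sampling from it, and each sample is a hard-attention head with randomly perturbed scores. So hard attention is a faithful model of those softmax computations that survive small numerical errors. These include all confident predictions of standard encoders with small weights.

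Combining this simulation with our analysis of hard attention has several consequences:
\begin{itemize}
\item For every $L$, some task is solved with $L+1$ layers and logarithmic size, but needs polynomial size with $L$ layers (\S\ref{sec:depth}).
\item For error-tolerant encoders with polylogarithmically many heads, the optimal depth is exactly $\lceil\log_3(2k-1)\rceil$ for $k$ up to $2^{c\sqrt{\log N}}$. For hard attention we find it up to a constant factor for $k$ up to $N^c$ (\S\ref{sec:growing}).
\item Detecting three inputs that sum to zero needs polynomial size at every constant depth (\S\ref{sec:match}).
\end{itemize}

\section{Background}

\subsection{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $[a,b]=\{a,\dots,b\}$. Logarithms are binary unless marked otherwise. In each statement, $c>0$ is a sufficiently small absolute constant, the input length $N$ is sufficiently large, and $L\ge1$. Constants hidden by $O(\cdot)$ are absolute.

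In the task $\Hop_k$, the input is a permutation $\pi$ of $[N]$. Position $i$ holds the symbol $\pi(i)$ and must output $\pi^k(i)$.

Our upper bounds hold for all inputs, and our lower bounds hold on average over \emph{layered} inputs. For these, let $N=kn$ and identify $[N]$ with $[k]\times[n]$. Draw independent uniform permutations $\pi_1,\dots,\pi_k$ of $[n]$ and put
\[\pi(t,u)=(t+1,\pi_t(u)),\]
reading $k+1$ as $1$. The \emph{accuracy} of an encoder is the probability that it is right at position $(1,u)$, for a uniformly random $u$.

A function $g$ on a Boolean cube is \emph{sensitive} to a coordinate at the point $z$ if flipping that coordinate of $z$ changes the value of $g$.

\subsection{Transformer variants}

We consider three kinds of encoder, each of which may depend arbitrarily on $N$.
\begin{itemize}
\item \emph{Hard-attention encoders} have arbitrary score functions and position-wise computations. Only the numbers of layers and heads are limited.
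\item \emph{Softmax encoders} are equally general, but their answers count only if they survive an error of size $\eta$ in each attention output. Scores may be arbitrarily large, so heads can retrieve individual positions.
\item \emph{Standard encoders} use bilinear scores and ReLU networks, with bounded width and weights. They compute exactly over the reals, and we assume nothing about their tolerance of errors.
\end{itemize}
All three allow arbitrary masks, so the lower bounds apply to decoders too.

\subsection{Previous work}

Hard-attention encoders of constant width lie in $\mathrm{AC}^0$ \citep{hao}; see also \citet{hahn}. Circuit lower bounds for short paths \citep{cost} therefore limit them. But the translation to circuits loses a constant factor in depth, so it does not separate $L$ from $L+1$ layers. It also says nothing directly about Match3, which is in $\mathrm{AC}^0$. The depth hierarchy of \citet{yca} comes from temporal logic, which in their translation captures only position embeddings with finite image.

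For softmax attention, \citet{knee} separate depths of causally masked transformers of constant width, with fixed precision outside attention. \citet{cpw} prove polynomial size separations between depths of decoders. They also show that comparable bounds for encoders with logarithmic precision would imply new circuit lower bounds. Unconditional bounds that allow both full attention and logarithmic precision concern one layer \citep{sht23,peng}; see also \citet{ksw}.

\citet{sht24} solve a $k$-hop task in $\log k+O(1)$ layers. For polynomially large $k$, they show that $\Omega(\log k)$ layers are needed, assuming a conjecture about massively parallel computation. \citet{ye} obtain a reach of $3^L$ for graph connectivity, with a matching bound for a restricted architecture. We know of no earlier separation of consecutive depths for encoders with arbitrary position embeddings and growing width.

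Simulations of hard by soft attention are given by \citet{ysca} and \citet{brosamle}. The link between small weights and low sensitivity is studied by \citet{hahn} and \citet{hahnrofin}.

Our lower bound adapts the method that \citet{rossman} introduced for the clique problem: plant a pattern in a random input, and track which parts of it each gate depends on. We add two things. Hashing lets us avoid a union bound over the $N^2$ attention scores, and shows that a layer merges only three parts. Limiting the number of parts removed at once lets $k$ grow far beyond $\log N$.

\section{Hard-Attention Encoders}\label{sec:hard}

\subsection{Definition}

We use a normal form like that of \citet{hao}, in which a position remembers everything it has seen. On input $x\in\Sigma^N$, the initial \emph{state} of position $i$ is $y_i^0=(i,x_i)$. Layer $\ell\in[L]$ has $H$ heads, and head $h$ has an arbitrary real-valued score function $s_{\ell,h}$. At position $i$, it selects the least $j$ that maximizes $s_{\ell,h}(y_i^{\ell-1},y_j^{\ell-1})$. Calling this position $j_h$, the new state is
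\[y_i^\ell=(y_i^{\ell-1},y_{j_1}^{\ell-1},\dots,y_{j_H}^{\ell-1}).\]
The output at position $i$ is an arbitrary function of $y_i^L$. A \emph{randomized} encoder is a probability distribution over such encoders.

Position embeddings, masks, other tie-breaking orders and feed-forward networks can all be folded into the scores and the output function. In particular, the transformers of \citet{yca} are a special case.

\subsection{Example: tripling}\label{sec:example}

After $\ell$ layers, let position $i$ hold the two ends of a path of $3^\ell$ hops:
\[\mathit{first}(i)=\pi^{-(3^\ell-1)/2}(i),\qquad \mathit{last}(i)=\pi^{(3^\ell+1)/2}(i).\]
For $\ell=0$ these are $i$ and $\pi(i)$. In the next layer, one head finds the unique $j$ with $\mathit{first}(j)=\mathit{last}(i)$ and reads $\mathit{last}(j)$. A second head finds the unique $j$ with $\mathit{last}(j)=\mathit{first}(i)$ and reads $\mathit{first}(j)$. This restores the invariant, so layers $1,2,3,4$ reach $2,5,14,41$ hops ahead.

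To reach any $k\le(3^L+1)/2$, use balanced ternary notation to write
\[k-1=\sum_{\ell=0}^{L-1}d_\ell3^\ell,\qquad d_\ell\in\{-1,0,1\}.\]
Start a third pointer at $\pi(i)$. In layer $\ell+1$, a third head applies $\pi^{d_\ell3^\ell}$ to this pointer by one of the two lookups above, or does nothing if $d_\ell=0$. The pointer ends at $\pi^k(i)$.

\subsection{Sensitivity}

A state can depend on the whole input, since selecting one position reveals that no other scored higher. Nevertheless, at a random input it is sensitive to few changes. Put
\[\tau=\lceil5\log N\rceil,\qquad S=(36H\tau)^{L+1}.\]

\begin{lemma}\label{lem:sens}
Let $L,H\le N$. Suppose that the input is a function of a uniformly random $z\in\{0,1\}^I$, and each input symbol depends on at most one bit of $z$. Let $g$ be the state at a fixed position and layer. Let $I_1,I_2\subseteq I$ have size $m\le N$, and draw $c_1\in I_1$ and $c_2\in I_2$ uniformly, independently of each other and of $z$. Then
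\begin{align*}
\Pr[g\text{ is sensitive to }c_1\text{ at }z]&\le 3S/m,\\
\Pr[g\text{ is sensitive to both }c_1\text{ and }c_2\text{ at }z]&\le 3S^2/m^2.
\end{align*}
\end{lemma}
\begin{proof}
See Appendix~\ref{app:sens}. Each layer is simplified by one random restriction.
\end{proof}

When $m$ is close to $N$, the second bound survives a union bound over all positions. So, typically, \emph{no} position notices both of two independent changes.

\subsection{Tripling is optimal}

\begin{theorem}\label{thm:hard}
A randomized hard-attention encoder with $L$ layers and $H$ heads has accuracy $O(N^{-c})$ on $\Hop_k$ in each of the following cases:
\begin{enumerate}
\item[(a)] $k>(3^L+1)/2$ and $(kH\log N)^L\le N^c$;
\item[(b)] $k>16^L$ and $k\,(H\log N)^L\le N^c$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Appendices~\ref{app:plant}--\ref{app:hard}. We plant a path and track the hops that each state depends on. If a hop is irrelevant to a state, we may break it, which makes the two sides of the path independent. By Lemma~\ref{lem:sens}, the state then depends on only one side. So the relevant hops form an interval, and we show that in case (a) its length at most triples in each layer.
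\end{proof}

\section{Softmax Encoders}

\subsection{Definition}

A \emph{softmax encoder} starts from states $e_i^0=(i,x_i)$. Head $h$ of layer $\ell$ has an arbitrary score function $s_{\ell,h}$ with values in $\mathbb R\cup\{-\infty\}$, and an arbitrary value function $v_{\ell,h}$ with values in $[-1,1]^d$. Its output at position $i$ is
\[a_{i,h}=\frac{\sum_j\exp\bigl(s_{\ell,h}(e_i^{\ell-1},e_j^{\ell-1})\bigr)\,v_{\ell,h}(e_j^{\ell-1})}{\sum_j\exp\bigl(s_{\ell,h}(e_i^{\ell-1},e_j^{\ell-1})\bigr)},\]
or $0$ if every score is $-\infty$. The new state is $e_i^\ell=F_\ell(e_i^{\ell-1},a_{i,1},\dots,a_{i,H})$ for an arbitrary function $F_\ell$. The output at $i$ is an arbitrary function of $e_i^L$.

For $0<\eta\le1$, an \emph{$\eta$-run} is a computation in which each $a_{i,h}$, in each layer, may be replaced by any vector that is within $\eta$ of it in every coordinate. The encoder is \emph{$\eta$-correct} on an input at a position if all $\eta$-runs give the right output there. Its \emph{$\eta$-accuracy} on $\Hop_k$ is defined like accuracy, with this notion of correctness. We measure its resources by
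\[\widetilde H=H\eta^{-2}\log(Nd).\]

\subsection{Equivalence with hard attention}\label{sec:equiv}

\begin{theorem}\label{thm:equiv}
Let $L,H\le N$.
\begin{enumerate}
\item[(a)] For every softmax encoder with $L$ layers and every $\eta$, there is a randomized hard-attention encoder with $L$ layers and $O(\widetilde H)$ heads with the following property. On each input, with probability at least $1-1/N$, its outputs are those of some $\eta$-run.
\item[(b)] For every hard-attention encoder with $L$ layers and $H$ heads, there is a softmax encoder with $L$ layers, $H$ heads and $d\le(H+1)^L\lceil\log(N|\Sigma|)\rceil$, all of whose $\frac12$-runs give the same outputs.
\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix~\ref{app:equiv}. Part (a) samples from each head, and part (b) sharpens each head.
\end{proof}

The next result follows at once from Theorems~\ref{thm:hard} and~\ref{thm:equiv}(a).

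\begin{corollary}\label{cor:robust}
A softmax encoder with $L$ layers has $\eta$-accuracy $O(N^{-c})$ on $\Hop_k$ if $k>(3^L+1)/2$ and $(k\widetilde H)^L\le N^c$. The same holds if $k>16^L$ and $k\widetilde H^L\le N^c$.
\end{corollary}

\subsection{Standard encoders}\label{sec:standard}

A \emph{standard encoder} embeds each pair $(i,x_i)$ as an arbitrary vector $e_i\in\mathbb R^d$. Each layer computes
\[f_i=e_i+\sum_{h=1}^H\sum_j\operatorname{softmax}_j(e_i^\top A_he_j)\,V_he_j,\qquad e_i'=f_i+W_2\operatorname{ReLU}(W_1f_i+b_1)+b_2,\]
where each head may have any mask. A linear map of the last $e_i$ gives logits, and their softmax is the output distribution at $i$.

The encoder has \emph{size} $W\ge2$ if $d$, $H$ and the hidden widths are at most $W$, and all parameters and embedding coordinates have absolute value at most $W$.

\begin{lemma}\label{lem:lip}
A standard encoder with $L$ layers and size $W$ can be written as a softmax encoder with the same $L$, $H$ and $d$. Moreover, for some $\eta=W^{-O(L^2)}$, every $\eta$-run has logits within $1/100$ of the exact ones.
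\end{lemma}
\begin{proof}
See Appendix~\ref{app:lip}.
\end{proof}

\begin{theorem}\label{thm:standard}
\begin{enumerate}
\item[(a)] If $k\le(3^L+1)/2$, some standard encoder with $L$ layers, three heads and size $O(\log N)$ gives the right answer to $\Hop_k$ probability at least $1-1/N$, on every input and at every position.
\item[(b)] Suppose that $k>(3^L+1)/2$ and $(kW^{L^2}\log N)^L\le N^c$. Then every standard encoder with $L$ layers and size $W$ gives the right answer expected probability $O(N^{-c})$, on a random layered input at a random position $(1,u)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Appendix~\ref{app:standard}.
\end{proof}

Part (b) also holds with layer normalization, provided that its stabilizing constant is at least $1/W$. That map is bounded by $W^{O(1)}$ and is $W^{O(1)}$-Lipschitz, which is all that the proof of Lemma~\ref{lem:lip} needs.

\section{Further Results}

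\subsection{Depth hierarchy}\label{sec:depth}

Taking $k=(3^L+3)/2$ in Theorem~\ref{thm:standard} separates consecutive depths.

\begin{corollary}
For every $L$, there is a task that standard encoders with $L+1$ layers and size $O(\log N)$ solve with probability $1-1/N$, but on which standard encoders with $L$ layers need size $N^{\Omega(1/L^3)}$ to succeed with constant probability.
\end{corollary}

By Theorem~\ref{thm:hard}, the same task separates $L$ from $L+1$ layers of hard attention, with any position embedding and any combination of masks.

\subsection{Growing numbers of hops}\label{sec:growing}

\begin{corollary}
Let $k\ge2$ divide $N$.
\begin{enumerate}
\item[(a)] Consider softmax encoders with $\widetilde H\le(\log N)^a$, for a constant $a\ge2$. If $k\le2^{c\sqrt{\log N}}$, the least depth at which such an encoder is $\eta$-correct on all instances of $\Hop_k$ is exactly $\lceil\log_3(2k-1)\rceil$.
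\item[(b)] If $k\le N^c$ and $\log N\le H\le N$, the least depth at which a hard-attention encoder with $H$ heads solves $\Hop_k$ is
\[\Theta\bigl(\min\{\log k,\ \log N/\log H\}\bigr).\]
\end{enumerate}
\end{corollary}
\begin{proof}
Depth $0$ never suffices.

For (a), the construction in Appendix~\ref{app:standard} is $\frac14$-correct with three heads and $d=\lceil\log N\rceil$. If $L<\log_3(2k-1)$, then $L\log(k\widetilde H)=O(c^2\log N)$ for large $N$, so Corollary~\ref{cor:robust} applies.

For (b), the lower bound is Theorem~\ref{thm:hard}(b). One upper bound is in Section~\ref{sec:example}. For the other, let position $i$ read positions $i+jH^{\ell-1}\pmod N$, for $0\le j<H$, in layer $\ell$. After $\lceil\log N/\log H\rceil$ layers, it has seen the whole input.
\end{proof}

The last construction also shows that the exponent $\Omega(1/L)$ in Table~\ref{tab:results} is optimal up to a constant factor.

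\subsection{Matching triples}\label{sec:match}

In $\Match$, the input is $x\in\mathbb Z_M^N$, and position $i$ must decide whether $x_i+x_j+x_{j'}=0$ for some $j$ and $j'$. \citet{sht23} proved that one layer needs polynomial size. They conjectured that multi-layer transformers need polynomial width, depth or precision.

\begin{theorem}\label{thm:match}
Let $M\ge N^3$. There is a distribution over inputs and positions on which every hard-attention encoder with $(H\log N)^L\le N^c$ answers $\Match$ correctly with probability at most $\frac12+O(N^{-c})$.
\end{theorem}
\begin{proof}
See Appendix~\ref{app:match}. We plant a triple and show that no state depends on more than one of its members.
\end{proof}

\begin{corollary}
Let $M\ge N^3$. No softmax encoder with $\widetilde H^L\le N^c$ is $\eta$-correct on all instances of $\Match$. No standard encoder with $(W^{L^2}\log N)^L\le N^c$ always gives the right answer probability at least $2/3$.
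\end{corollary}
\begin{proof}
The first claim follows from Theorems~\ref{thm:equiv}(a) and~\ref{thm:match}. For the second, Lemma~\ref{lem:lip} shows that choosing the more probable answer would be $\eta$-correct for some $\eta=W^{-O(L^2)}$.
\end{proof}

\section{Limitations}

Our bounds do not cover encoders that rely on resolving differences of order $1/N$ in attention outputs, as exact counting does. Such encoders can be built with logarithmic precision and polynomially large weights, and lower bounds for them face the barrier identified by \citet{cpw}. So we do not prove the Match3 conjecture in full. We also do not prove an $\Omega(\log N)$ depth bound for polynomially many hops.

For standard encoders, we bound the probability given to the right answer. We do not rule out that it is ranked first by a vanishing margin.

Finally, our tasks use alphabets that grow with $N$, and the exact threshold $(3^L+1)/2$ is for the version of pointer chasing in which each position answers its own query.

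\appendix

\section{Proofs for Section~\ref{sec:hard} (Hard-Attention Encoders)}

\subsection{Proof of Lemma~\ref{lem:sens} (sensitivity)}\label{app:sens}

A \emph{$p$-restriction} independently leaves each variable free with probability $p$, and otherwise sets it to a uniform bit. We need the switching lemma of \citet{hastad} in a form that identifies the first true term. For completeness we include Razborov's proof, as presented by \citet{beame}.

\begin{lemma}\label{lem:switch}
Take an ordered list of conjunctions of at most $b$ literals each, such that every assignment satisfies one of them. After a $p$-restriction, the index of the first true conjunction has a decision tree of depth less than $\tau$, except with probability $(8pb/(1-p))^\tau$.
\end{lemma}
\begin{proof}
Given a restriction $\rho$, consider the tree that takes the first conjunction not yet falsified and queries all of its free variables. It stops if that conjunction is now true, and repeats otherwise. This tree finds the first true conjunction.

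Suppose that some branch makes at least $\tau$ queries, and keep the first $\tau$. They fall into blocks, one for each conjunction visited. Let $\rho'$ extend $\rho$ by setting the variables of each block to agree with that block's conjunction. For each query, record its place in its conjunction, its answer on the branch, and whether it ends a block. There are at most $(4b)^\tau$ records.

The record and $\rho'$ determine $\rho$. Indeed, the first conjunction not falsified by $\rho'$ is the first one visited. The record identifies its block. We replace the values on this block by the recorded answers, and continue in the same way to find all the blocks.

Since $\Pr[\rho]=(2p/(1-p))^\tau\Pr[\rho']$, summing over $\rho'$ and the records gives the bound.
\end{proof}

Let $w=H\tau$ and $p=1/(36w)$. Apply $L$ successive $p$-restrictions. We claim that after $\ell$ of them, every state in layer $\ell$ has a decision tree of depth at most $w$, except with probability $\ell NH2^{-\tau}$. For $\ell=0$, depth $1$ suffices.

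For the inductive step, fix a position $i$ and a head. For each position $j$, and each consistent pair of leaves from the trees for $y_i^{\ell-1}$ and $y_j^{\ell-1}$, form the conjunction of the two branches. It has at most $2w$ literals, and it determines both states and their score. Order these conjunctions by decreasing score, and then by increasing $j$.

Each assignment satisfies exactly one conjunction for each $j$. So the first true one determines $y_i^{\ell-1}$ and the selected state. We have $16pw/(1-p)<\frac12$, so by Lemma~\ref{lem:switch} it is found by a tree of depth less than $\tau$, except with probability $2^{-\tau}$. Running the trees of all $H$ heads computes $y_i^\ell$. A union bound proves the claim.

We now pass from decision trees to sensitivity, in the manner of \citet{lmn}. The last state of a position contains its earlier ones, so we may assume that $g$ is in layer $L$. Fill in the remaining free variables uniformly to obtain $z$. Then $z$ is uniform, and each variable was left free with probability $p^L$, independently of $z$ and of the other variables.

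Suppose that $g$ is sensitive to more than $S$ coordinates at $z$. The number of these left free is binomial with mean at least $Sp^L=36w$. By Chebyshev's inequality, it exceeds $w$ with probability at least $\frac12$, and in that case the restricted $g$ has no tree of depth $w$. Therefore
\[\Pr_z[g\text{ is sensitive to more than }S\text{ coordinates}]\le2LNH2^{-\tau}\le2/N^2.\]
The two probabilities in the lemma are thus at most $S/m+2/N^2$ and $S^2/m^2+2/N^2$. Since $m\le N$, the lemma follows. \qed

\subsection{Planting a path}\label{app:plant}

Call the numbers $0,\dots,n-1$ \emph{lines}, and let $\varphi_0,\dots,\varphi_k$ be independent uniform bijections from the lines to $[n]$. For a set $Z\subseteq[k]$ of \emph{broken} hops, let $x_Z$ be the layered input with
\[\pi_t=\varphi_t\,\sigma_t\,\varphi_{t-1}^{-1},\qquad
\sigma_t=\begin{cases}\text{the identity}&t\in Z,\\ \text{the transposition of lines }t-1\text{ and }t&t\notin Z.\end{cases}\]
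Let $i_*=(1,\varphi_0(0))$. The pair $(x_\emptyset,i_*)$ has the distribution used to define accuracy. In $x_\emptyset$, the path from $i_*$ visits lines $0,1,\dots,k$, so the right answer is $(1,\varphi_k(k))$.

Let $m=\lfloor n/(k+1)\rfloor$.

\begin{lemma}\label{lem:plant}
Let $g$ be the state at a fixed position and layer of a hard-attention encoder with at most $L$ layers and $H$ heads.
\begin{enumerate}
\item[(i)] For all $Z,Z'\subseteq[k]$, we have $\Pr[g(x_Z)\ne g(x_{Z'})]\le6S/m$.
\item[(ii)] Let $t\in[k]$, let $a,a'\subseteq[1,t-1]$, and let $b,b'\subseteq[t+1,k]$. Write $G(a,b)=g(x_{a\cup\{t\}\cup b})$. Then
\[\Pr[G(a',b)\ne G(a,b)\text{ and }G(a,b')\ne G(a,b)]\le12S^2/m^2.\]
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (ii) first. Set aside $m$ disjoint groups of $k+1$ lines, and number each group from $0$ to $k$. Its \emph{left half} consists of lines $0,\dots,t-1$, and its \emph{right half} consists of lines $t,\dots,k$. Give each half one bit of a vector $z$.

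A left half transposes its lines $s-1$ and $s$ at each hop $s\in[1,t-1]\setminus a$ if its bit is $0$. If its bit is $1$, it uses $a'$ in place of $a$. A right half does the same on $[t+1,k]$, using $b$ or $b'$. Let $\sigma_s(z)$ be the product of all these disjoint transpositions at hop $s$. Let $X(z)$ be the input with $\pi_s=\varphi_s\sigma_s(z)\varphi_{s-1}^{-1}$.

For fixed $\varphi$, each symbol of $X(z)$ depends on at most one bit. Draw a left half $c_1$ and a right half $c_2$ independently. By Lemma~\ref{lem:sens}, conditional on $z_{c_1}=z_{c_2}=0$, the state $g$ is sensitive to both with probability at most $12S^2/m^2$.

It remains to identify this event with the one in (ii). Fix $c_1$, $c_2$ and such a $z$, and let $\varphi$ be random. Write $\sigma_s=\theta_s\sigma'_s$, where $\sigma'_s$ comes from the two chosen halves and $\theta_s$ from all the others. Put $\varphi'_s=\varphi_s\theta_s\cdots\theta_1$ and $\varphi'_0=\varphi_0$. The $\theta$'s and the $\sigma'$'s move disjoint sets of lines, so
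\[\varphi_s\theta_s\sigma'_s\varphi_{s-1}^{-1}=\varphi'_s\sigma'_s(\varphi'_{s-1})^{-1}.\]
The bijections $\varphi'_s$ are again independent and uniform, and do not depend on the bits $z_{c_1}$ and $z_{c_2}$. Rename the lines of the two chosen halves $0,\dots,k$. We see that $X(z)$ and its two neighbors in directions $c_1$ and $c_2$ have the same joint distribution as the three inputs in (ii).

For (i), give each whole group one bit, which selects $Z$ or $Z'$. Argue in the same way, using the first bound of Lemma~\ref{lem:sens}.
\end{proof}

\subsection{Probes}\label{app:probes}

We may assume that $H\ge2$. Partition the positions into \emph{buckets}. Given a layer $\ell$, a position $i$, a head and a nonempty bucket, the corresponding \emph{probe} is $(y_i^{\ell-1},y_j^{\ell-1})$, where $j$ is the position that the head would select if confined to that bucket. A \emph{probe pair} consists of two probes, possibly equal, with the same $\ell$ and $i$.

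We use two facts about probes.
\begin{itemize}
\item The state $y_i^\ell$ is a function of the probes at $(\ell,i)$, because each head selects the best of its bucket winners.
\item A probe pair carries the same information as a state of another encoder with $\ell$ layers and $H$ heads. So Lemmas~\ref{lem:sens} and~\ref{lem:plant} apply to it.
\end{itemize}

Let $U=n^{1/40}$. Assign positions to $B=\lceil U^{11}\rceil$ buckets, independently and uniformly at random. Let $\cZ$ be a nonempty family of subsets of $[k]$ that is closed under taking subsets. Call a position $j$ \emph{active} if $y_j^L(x_Z)\ne y_j^L(x_\emptyset)$ for some $Z\in\cZ$.

\begin{lemma}\label{lem:good}
Suppose that $S$, $k+1$ and $|\cZ|$ are at most $U$. With probability $1-O(1/U)$, both of the following hold.
\begin{enumerate}
\item[(G1)] Each bucket contains at most one active position.
\item[(G2)] For no probe pair $g$ and no $t\in[k]$ does the function $G(a,b)=g(x_{a\cup\{t\}\cup b})$ depend on both of its arguments. Here $a$ and $b$ range over the members of $\cZ$ contained in $[1,t-1]$ and $[t+1,k]$, respectively.
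\end{enumerate}
\end{lemma}
\begin{proof}
We have $L,H\le S\le U$, $N\le Un$ and $m\ge n/(2U)$.

By Lemma~\ref{lem:plant}(i), the expected number of active positions is at most $N|\cZ|\cdot6S/m\le12U^4$. So there are at most $U^5$ of them, except with probability $12/U$. The buckets are independent of the inputs, so two of these positions share a bucket with probability at most $U^{10}/B\le1/U$.

If $G$ depends on both arguments, choose $a$ such that $G(a,\cdot)$ is not constant, and $b$ such that $G(\cdot,b)$ is not constant. Then the event of Lemma~\ref{lem:plant}(ii) occurs for some $a'$ and $b'$. For any fixed buckets, a union bound shows that (G2) fails with probability at most
\[LN(HB)^2\cdot k|\cZ|^4\cdot\frac{12S^2}{m^2}=O(U^{35}/n)=O(1/U).\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard} (tripling is optimal)}\label{app:hard}

It is enough to treat deterministic encoders. In each case of the theorem, we choose families $\cZ_1\subseteq\dots\subseteq\cZ_{L+1}=\cZ$ that are closed under subsets, where $\cZ_1$ consists of the sets of size at most $1$. For small enough $c$, the hypotheses of Lemma~\ref{lem:good} will hold. We assume (G1) and (G2) from now on.

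For a function $g$ of the input, define its set of \emph{relevant hops of order $r$} as
\[R_r(g)=\{t:\ g(x_Z)\ne g(x_{Z\setminus\{t\}})\text{ for some }Z\in\cZ_r\}.\]
These sets grow with $r$. If $g$ is a function of $g_1,\dots,g_q$, then $R_r(g)\subseteq\bigcup_jR_r(g_j)$. The following two properties drive the proof.

\medskip\noindent\emph{Few sources.} Let $u$ be a probe at $(\ell,i)$. It is a function of $y_i^{\ell-1}$ and the states in its bucket. By (G1),
\begin{equation}\label{eq:sources}
R_r(u)\subseteq R_r(y_i^{\ell-1})\cup R_r(y_j^{\ell-1})
\end{equation}
for a single position $j$. For a probe pair, $R_r$ is therefore covered by the relevant sets of \emph{three} states from layer $\ell-1$.

\medskip\noindent\emph{No gaps.} Let $g$ be a probe pair, let $r\le L$, and let $t_1<t<t_2$ with $t_1,t_2\in R_r(g)$. Suppose that $Z\cup\{t\}\in\cZ_{r+1}$ for every $Z\in\cZ_r$ that contains $t_1$ or $t_2$. Then $t\in R_{r+1}(g)$.

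To see this, suppose that $t\notin R_{r+1}(g)$. Take $Z\in\cZ_r$ with $g(x_Z)\ne g(x_{Z\setminus\{t_1\}})$. Adding $t$ to both sets keeps them in $\cZ_{r+1}$, so it changes neither value. Hence the function $G$ in (G2) depends on its first argument. The same reasoning for $t_2$ shows that it depends on its second argument, a contradiction.

\medskip
Note also that the symbol at $i_*$ differs between $x_\emptyset$ and $x_{\{1\}}$. So hop $1$ is relevant, at every order, to every state and probe at $i_*$.

\paragraph{Case (a).}
Let $\cZ_r$ consist of the sets of size at most $r$, so that $|\cZ|\le(k+1)^{L+1}$. The no-gaps property now applies to every $t$. Thus, for a probe pair $g$,
\begin{equation}\label{eq:gaps}
t_1,t_2\in R_r(g)\quad\Longrightarrow\quad[t_1,t_2]\subseteq R_{r+1}(g).
\end{equation}
We prove by induction on $\ell$ that, with $r=L+1-\ell$,
\[|R_r(y_i^\ell)|\le3^\ell\ \text{ for all }i,\qquad R_r(y_{i_*}^\ell)\subseteq[1,(3^\ell+1)/2].\]
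For $\ell=0$, the symbol at a position $(t,u)$ depends only on whether $t\in Z$, so both claims hold.

Let $\ell\ge1$. If $R_r(y_i^\ell)$ is nonempty, let $t_1$ and $t_2$ be its least and greatest elements. Each is relevant to some probe at $(\ell,i)$, so both lie in $R_r(g)$ for some probe pair $g$. By \eqref{eq:gaps}, \eqref{eq:sources} and the induction hypothesis,
\[|[t_1,t_2]|\le|R_{r+1}(g)|\le3\cdot3^{\ell-1}.\]
This proves the first claim.

Next, any $t\in R_r(y_{i_*}^\ell)$ lies in $R_r(u)$ for some probe $u$ at $(\ell,i_*)$. We also have $1\in R_r(u)$. Applying \eqref{eq:gaps} to the pair $(u,u)$, and then \eqref{eq:sources}, gives
\[t\le|R_{r+1}(u)|\le\frac{3^{\ell-1}+1}2+3^{\ell-1}=\frac{3^\ell+1}2.\]
This completes the induction. In particular, $k\notin R_1(y_{i_*}^L)$.

\paragraph{Case (b).}
We use fewer sets of broken hops. Let $\Gamma(t)$ contain each $s\in[k]$ such that, for some $j\ge0$ with $2^j\le k$, the number $s$ is a multiple of $2^j$ and $|s-t|\le16\cdot2^j$. Then $t\in\Gamma(t)$ and $|\Gamma(t)|=O(\log k)$.

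Consider sequences of $r$ hops in which each term after the first lies in $\Gamma(t)$ for some earlier term $t$. Let $\cZ_r$ consist of all subsets of such sequences. Since $L\le\log N$, we have $|\cZ|\le k(\log N)^{O(L)}$. The no-gaps property applies whenever $t\in\Gamma(t_1)\cap\Gamma(t_2)$.

We prove by induction that any two elements of $R_{L+1-\ell}(y_i^\ell)$ differ by less than $16^\ell$. This is clear for $\ell=0$. Suppose that it first fails in layer $\ell\ge1$, and put $r=L+1-\ell$. As before, some probe pair $g$ has $t_1,t_2\in R_r(g)$ with $t_2-t_1\ge16^\ell$.

Choose $j$ with $8\cdot2^j\le t_2-t_1<16\cdot2^j$, so that $2^j>16^{\ell-1}$. At least seven multiples of $2^j$ lie strictly between $t_1$ and $t_2$. They belong to $\Gamma(t_1)\cap\Gamma(t_2)$, and hence to $R_{r+1}(g)$. But $R_{r+1}(g)$ is covered by three sets of diameter less than $16^{\ell-1}$, each of which contains at most one such multiple. This is a contradiction.

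Since $1\in R_1(y_{i_*}^L)$ and $k>16^L$, we again have $k\notin R_1(y_{i_*}^L)$.

\paragraph{Conclusion.}
In both cases, with probability $1-O(1/U)$, the output at $i_*$ is the same on $x_\emptyset$ and on $x_{\{k\}}$.

In $x_{\{k\}}$, no transposition touches any of the lines $k,\dots,n-1$. So applying one permutation of these lines to all of $\varphi_0,\dots,\varphi_k$ changes neither $x_{\{k\}}$ nor $i_*$. Consequently, any function of $(x_{\{k\}},i_*)$ equals $(1,\varphi_k(k))$ with probability at most $1/(n-k)$.

The accuracy is therefore at most $O(1/U)+1/(n-k)$. Since $n\ge N^{1-c}$, this is $O(N^{-c})$. \qed

\section{Proofs for Section 4 (Softmax Encoders)}

\subsection{Proof of Theorem~\ref{thm:equiv} (equivalence with hard attention)}\label{app:equiv}

For (a), we use the Gumbel-max identity \citep[see][]{maddison}. It says that if $\gamma_1,\dots,\gamma_N$ are independent standard Gumbel variables, then $\arg\max_j(s_j+\gamma_j)$ equals $j$ with probability proportional to $\exp(s_j)$.

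Replace each softmax head by
\[T=\lceil2\eta^{-2}\ln(2LHN^2d)\rceil\]
hard heads. Each uses the original score plus its own Gumbel variable for each pair $(i,j)$. Use the mean of the $T$ selected value vectors in place of $a_{i,h}$. If the selected score is $-\infty$, use $0$, which is exact.

Once the Gumbel variables are fixed, the resulting state $e_i^\ell$ is a function of the hard-attention state $y_i^\ell$, by induction on $\ell$. There are finitely many such states, so $-\infty$ can be replaced by a low enough real number. This defines a hard-attention encoder with $HT=O(\widetilde H)$ heads.

Fix an input, and condition on the earlier layers. The $T$ selections are then independent samples from the softmax distribution determined by the current states. By Hoeffding's inequality, a given coordinate of their mean is off by more than $\eta$ with probability at most $2\exp(-T\eta^2/2)$. A union bound over the $LHNd$ coordinates shows that the computation is an $\eta$-run, except with probability $1/N$.

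For (b), a state contains at most $(H+1)^L$ pairs $(j,x_j)$. Take a $\pm1$ code of the state as the value vector. Subtract a tiny multiple of $j$ from each score to break ties. Then scale the scores until the winner always has softmax weight at least $7/8$.

The head's output is now within $1/4$ of the winner's code. In a $\frac12$-run it is within $3/4$, so $F_\ell$ recovers the selected state by taking signs. \qed

\subsection{Proof of Lemma~\ref{lem:lip} (standard encoders tolerate errors)}\label{app:lip}

All norms are maximum norms. Consider any computation in which each head's output is off by at most $1$. Attention takes convex combinations, so each layer multiplies a bound on the activations by at most $W^{O(1)}$. Hence all activations are at most some $Y=W^{O(L)}$.

Divide the value vectors by $W^2Y$, and let $F_\ell$ undo this scaling. The values then lie in $[-1,1]^d$ in every $\eta$-run with $\eta\le1/(W^2Y)$. Outside these runs, clip them. The position is kept as part of the state so that the scores can encode masks.

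Suppose that the states of an $\eta$-run differ from the exact states by at most $\Delta$ before some layer. Then the unmasked scores differ by at most $2W^3Y\Delta$. Softmax is $2$-Lipschitz from the maximum norm to the $\ell_1$ norm. So the unscaled outputs of a head differ by at most
\[4W^3Y\Delta\cdot W^2Y+W^2\Delta+W^2Y\eta.\]
The rest of the layer is $W^{O(1)}$-Lipschitz, so the new states differ by at most $W^{O(L)}(\Delta+\eta)$. After $L$ layers, the logits differ by at most $W^{O(L^2)}\eta$. \qed

\subsection{Proof of Theorem~\ref{thm:standard} (the threshold for standard encoders)}\label{app:standard}

For (a), we implement Section~\ref{sec:example}. Encode positions injectively in $\{-1,1\}^b$, where $b=\lceil\log N\rceil$. The state has three pointer registers and three scratch registers, each of dimension $b$. Initially, the pointer registers hold the codes of $i$, $\pi(i)$ and $\pi(i)$, and the scratch registers are zero.

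Each lookup uses $\beta=\ln(8N)$ times the inner product of the query and key codes as its score. The unique match beats every other position by at least $2\beta$. So the other positions have total weight at most $Ne^{-2\beta}=1/(64N)$. The head writes its output to its own scratch register, and that output is within $1/32$ of the desired code.

For each scratch coordinate $s$, the feed-forward network computes
\[\operatorname{ReLU}(2s+1)-\operatorname{ReLU}(2s-1)-1,\]
which is the sign of $s$ whenever $|s|\ge\frac12$. It adds this to the corresponding pointer coordinate. It also cancels the old pointer and scratch values, using $s=\operatorname{ReLU}(s)-\operatorname{ReLU}(-s)$. When $d_\ell=0$, the third head has zero values and the third pointer is left alone.

The registers are therefore exact after every layer. This remains true if each retrieved code is perturbed by $1/4$. Finally, the logit of an answer is $\beta$ times the inner product of its code with the third register. This gives the right answer probability at least $1-1/N$.

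For (b), take $\eta$ from Lemma~\ref{lem:lip}, so that $\widetilde H\le W^{O(L^2)}\log N$. Theorem~\ref{thm:equiv}(a) gives a randomized hard-attention encoder that outputs a distribution at each position. Let it sample its answer from that distribution. Its accuracy is $O(N^{-c})$ by Theorem~\ref{thm:hard}(a).

Except with probability $1/N$, its logits are within $1/100$ of the exact ones. In that case, the exact probability of the right answer is at most $e^{1/50}$ times the simulated probability. Taking expectations proves the claim. \qed

\section{Proof of Theorem~\ref{thm:match} (Matching Triples)}\label{app:match}

Let $U=N^{1/40}$. For small enough $c$, we have $S\le U$. Fix three disjoint blocks of $m=\lfloor N/3\rfloor$ positions, and draw $i_t$ uniformly from block $t$. Draw $x\in\mathbb Z_M^N$ and $v_1,v_2\in\mathbb Z_M$ uniformly, and put $v_3=-v_1-v_2$. For $Z\subseteq\{1,2,3\}$, let $x_Z$ be $x$ with $x_{i_t}$ replaced by $v_t$ for each $t\in Z$.

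The hard distribution gives $x_{\{1\}}$ or $x_{\{1,2,3\}}$ with equal probability, and asks for the answer at $i_1$. On $x_{\{1,2,3\}}$ the answer is yes. The input $x_{\{1\}}$ is uniform and independent of $i_1$, so its answer is no except with probability $O(N^2/M)=O(1/N)$.

Any two of the $v_t$ are independent and uniform. So we can apply Lemma~\ref{lem:sens} to a cube that has two independent uniform symbols at each position, with one bit choosing between them. For a fixed state or probe pair $g$, and for distinct $t$ and $t'$, this gives the following.
\begin{itemize}
\item We have $g(x_{\{t\}})\ne g(x_\emptyset)$ with probability at most $3S/m$.
\item The function $Z\mapsto g(x_Z)$ on subsets of $\{t,t'\}$ depends on both $t$ and $t'$ with probability at most $12S^2/m^2$. This is because such a function is sensitive to both at one of the four subsets.
\end{itemize}

Call a position $j$ active if $y_j^L(x_{\{t\}})\ne y_j^L(x_\emptyset)$ for some $t$. The expected number of active positions is $O(U)$. Use $B=\lceil U^{11}\rceil$ random buckets, as in Appendix~\ref{app:probes}. With probability $1-O(1/U)$, each bucket has at most one active position. The second event above occurs for some probe pair with probability
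\[O\bigl(LN(HB)^2S^2/m^2\bigr)=O(U^{27}/N).\]
Assume that neither failure occurs.

Let $R(g)$ be the set of $t$ on which $Z\mapsto g(x_Z)$ depends, where $Z$ now ranges over all eight subsets. We have $g(x_Z)=g(x_{Z\cap R(g)})$. It follows that no probe pair has $|R(g)|=2$, and that a state with $|R(g)|=1$ belongs to an active position.

We claim that every state has $|R|\le1$. This holds in layer $0$. Suppose that it holds in layer $\ell-1$, and consider the probes at $(\ell,i)$.

A probe $u$ depends on the state of $i$ and on at most one active position. So $|R(u)|\le2$, and considering the pair $(u,u)$ shows that $|R(u)|\le1$. Any probe pair then has $|R|\le2$, and hence $|R|\le1$. Thus all probes at $(\ell,i)$ together depend on at most one $t$, and so does $y_i^\ell$. This proves the claim.

Finally, $v_1\ne x_{i_1}$ except with probability $1/M$, and then $R(y_{i_1}^L)=\{1\}$. So, with probability $1-O(1/U)$, the encoder gives the same output at $i_1$ on $x_{\{1\}}$ and on $x_{\{1,2,3\}}$, although the right answers differ. \qed

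\end{document}
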